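\documentclass[12pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{On Galois covers of stably rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Combining a Noether--Fano type inequality for Laurent polynomials
with the Eichler mass formula, we construct a stably rational
complex variety that is not birational to the quotient of any
rational variety by a finite group.
\end{abstract}

\maketitle

Unless stated otherwise, the ground field is $\mathbb{C}$, and
varieties are irreducible.

\section{Introduction.}
\label{section:introduction}

The birational cancellation problem of Zariski was solved in
\cite{BCSS85}.

\begin{theorem}
\label{theorem:BCSS} There are threefolds that are stably
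rational\,\footnote{A variety $X$ is stably rational if
$X\times\mathbb{P}^{r}$ is rational for some $r$.} but not
rational.
\end{theorem}

By \cite{TZ26}, some smooth cubic threefolds have this property.
However, a cubic threefold has a unirational parametrization of
degree two, so it is birational to the quotient of a rational
variety by an involution. One may ask whether every unirational
variety, or at least every stably rational one, has a Galois
cover\footnote{A Galois cover is a dominant rational map
$Y\dashrightarrow X$ such that $\mathbb{C}(Y)$ is a finite Galois
extension of $\mathbb{C}(X)$.} that is rational. The closest
result is due to Pukhlikov \cite{Pu20}.

\begin{theorem}
\label{theorem:Pukhlikov} A general hypersurface of degree $n+1$
in $\mathbb{P}^{n+1}$, where $n\geqslant 5$, has no rationally
connected Galois covers with non-trivial abelian Galois group.
\end{theorem}

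These hypersurfaces are not known to be unirational, so
Theorem~\ref{theorem:Pukhlikov} does not decide the question. We
show that the answer is negative for stably rational varieties,
even if one allows towers of Galois covers.

\begin{theorem}
\label{theorem:main} For every sufficiently large prime $p$, there
is a stably rational variety $X$ of dimension $2p-1$ with the
following property. If
$$
Y=X_{r}\dashrightarrow\cdots\dashrightarrow X_{1}\dashrightarrow X_{0}=X
$$
is a sequence of Galois covers, where $r\geqslant 0$, and $Y$ is
rationally connected, then $Y$ is not birational to a fibration
into rational curves. In particular, $Y$ is not rational.
\end{theorem}

Adjoining a radical gives a Galois extension, and every subgroup
of a finite nilpotent group is subnormal. So the theorem has the
following consequence.

\begin{corollary}
\label{corollary:main} The field $\mathbb{C}(X)$ is not the field
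of invariants of a finite subgroup of a Cremona group. No purely
transcendental extension of $\mathbb{C}$ is obtained from it by
successively adjoining radicals, and no dominant map
$\mathbb{P}^{2p-1}\dashrightarrow X$ has nilpotent monodromy
group.
\end{corollary}

The variety $X$ is the total space of a stably rational torus over
$\mathbb{C}(t)$. We show that its rationally connected Galois
covers all arise from the base $\mathbb{P}^{1}$. The argument is a
version of the Noether--Fano method of \cite{IsMa71}. As in
\cite{Pu20}, we exclude a Galois cover by bounding the
singularities of its branch divisor. The bound,
Theorem~\ref{theorem:local}, is an analogue for tori of the log
canonicity of theta divisors (see \cite{Ko95}), and we prove it
with the Cartier operator, in the spirit of Frobenius splitting
(see \cite{BrKu05}). The torus comes from a stably free module
over a quaternion order. Non-free modules of this kind were
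discovered by Swan \cite{Sw62}.

\section{Laurent polynomials.}
\label{section:Laurent}

Let $B$ be a smooth projective curve with function field $L$, let
$M$ be a lattice of rank $n$, and let $N$ be its dual. Put
$T=\mathrm{Spec}\,\mathbb{C}[M]$, and denote by $x^{m}$ the
monomial with exponent $m\in M$. The function field of $B\times T$
is the fraction field $L(M)$ of the factorial ring $L[M]$. Put
$$
\omega=\frac{dx_{1}}{x_{1}}\wedge\cdots\wedge\frac{dx_{n}}{x_{n}},
$$
where $x_{1},\ldots,x_{n}$ are the monomials given by a basis of
$M$.

Let $V$ be a smooth projective variety of dimension $n+1$, and let
$\psi\colon V\dashrightarrow B\times T$ be a dominant rational map
whose first component $q\colon V\to B$ is a morphism. For a prime
divisor $E\subset V$ with valuation $v_{E}$, define $u_{E}\in N$
by $\langle m,u_{E}\rangle=v_{E}(x^{m})$.

We call $E$ \emph{horizontal} if $q(E)=B$, and \emph{vertical}
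otherwise. Let $\tau\in L$ be any non-constant function in the
first case, and a local parameter at the point $q(E)$ in the
second. The integers
$$
b_{E}=v_{E}(\tau),\qquad
a_{E}=1+\mathrm{ord}_{E}\Big(\frac{d\tau}{\tau}\wedge\omega\Big)
$$
do not depend on $\tau$. We have $a_{E}\geqslant 0$, because a
wedge product of logarithmic differentials has at most simple
poles. Taking the divisor of the wedge product of $\omega$ with a
rational $1$-form on $B$, we get
\begin{equation}
\label{equation:canonical} K_{V}\sim
q^{*}(K_{B})+\sum_{E}\big(a_{E}+b_{E}-1\big)E.
\end{equation}

We call $E$ \emph{ordinary} if it is horizontal, $u_{E}=0$ and
$a_{E}=1$.

\begin{remark}
\label{remark:ordinary} Suppose that $E$ is horizontal and
$u_{E}=0$. Then $\psi$ is regular at a general point of $E$, and
$a_{E}-1$ is the vanishing order of its Jacobian. Hence
$a_{E}\geqslant 2$ if $E$ is not ordinary. If $E$ is ordinary,
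then $\psi$ is \'etale at a general point of $E$, so the
restriction of $v_{E}$ to $L(M)$ is the normalized valuation of an
irreducible element of $L[M]$.
\end{remark}

Let $f=\sum\alpha_{m}x^{m}\in L[M]$ have at least two non-zero
terms, and let $\Pi\subset M\otimes\mathbb{R}$ be its Newton
polytope. Put
$$
w_{E}(f)=\min_{m}v_{E}\big(\alpha_{m}x^{m}\big),\qquad
\ell(f)=\max\Big\{c\ \Big\vert\ cm\in\Pi-\Pi\ \text{for some}\ m\in M\setminus\{0\}\Big\}.
$$
Then $\ell(f)\geqslant 1$, and the maximum is attained, since
$\Pi-\Pi$ contains only finitely many lattice points. Our main
local tool is the following inequality.

\begin{theorem}
\label{theorem:local} For every prime divisor $E\subset V$, one
has
$$
v_{E}(f)\leqslant w_{E}(f)+\ell(f)\,a_{E}.
$$
\end{theorem}

\begin{proof}
Spread out $V$, $E$, $B$, $\psi$, $\tau$ and $f$ over a finitely
generated ring, and specialize to an algebraically closed field of
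characteristic $s$. For every large prime $s$, we can do this so
that $V$ and $B$ remain smooth, $E$ remains a prime divisor, and
$\Pi$, $u_{E}$, $a_{E}$, $v_{E}(f)$ and all $v_{E}(\alpha_{m})$
are unchanged. We keep the same notation for the specialization.

Let $\mathcal{C}$ be the Cartier operator on rational
$(n+1)$-forms on $V$ (see Section~1.3 in \cite{BrKu05}). It is
additive, it kills exact forms, and it fixes the form
$\eta=\frac{d\tau}{\tau}\wedge\omega$. It preserves regularity at
the generic point of $E$, and
$\mathcal{C}(h^{s}\xi)=h\,\mathcal{C}(\xi)$ for every rational
function $h$. Therefore, for every form $\xi\ne 0$, we have
\begin{equation}
\label{equation:Cartier}
1+\mathrm{ord}_{E}\big(\mathcal{C}(\xi)\big)\geqslant\frac{1+\mathrm{ord}_{E}(\xi)}{s}.
\end{equation}
Indeed, if $z$ is a local equation of $E$ and
$i=\lfloor\mathrm{ord}_{E}(\xi)/s\rfloor$, then $z^{-is}\xi$ is
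regular along $E$, so that
$\mathrm{ord}_{E}(\mathcal{C}(\xi))\geqslant i$.

Let $k$ be the largest integer such that $k\ell(f)<s$. The
function $w_{E}$ is a valuation of $L[M]$, namely a Gauss
extension of $v_{E}\vert_{L}$. So $f^{k}$ has a term
$\alpha x^{m_{0}}$ with $v_{E}(\alpha x^{m_{0}})=kw_{E}(f)$. Write
$$
h=\frac{f^{k}}{\alpha x^{m_{0}}}=1+\sum_{m\ne 0}\beta_{m}x^{m},
$$
where $\beta_{m}\in L$. Every exponent $m$ occurring in this sum
lies in $k(\Pi-\Pi)$. Hence $m\notin sM$, since otherwise
$\ell(f)\geqslant s/k$. If the $i$-th coordinate $m_{i}$ of $m$ is
not divisible by $s$, then
$$
\beta_{m}x^{m}\eta=\pm\,d\Big(\frac{\beta_{m}x^{m}}{m_{i}}\cdot\frac{d\tau}{\tau}\wedge\bigwedge_{j\ne i}\frac{dx_{j}}{x_{j}}\Big),
$$
because $d\beta_{m}\wedge d\tau=0$. Thus
$\mathcal{C}(h\eta)=\eta$, and \eqref{equation:Cartier} gives
$$
sa_{E}\geqslant k\big(v_{E}(f)-w_{E}(f)\big)+a_{E}.
$$
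It remains to divide by $k$ and let $s\to\infty$, so that
$s/k\to\ell(f)$.
\end{proof}

We also need the usual age estimate for a divisor that is fixed by
an automorphism.

\begin{lemma}
\label{lemma:age} Let $g$ be an automorphism of $V$ of finite
order $e\geqslant 2$. Suppose that $g$ acts on the monomials
through an automorphism of $M$ without non-zero fixed vectors, and
that $g$ fixes $E$ pointwise. Then $a_{E}\geqslant ne/2$.
\end{lemma}

\begin{proof}
The vector $u_{E}$ vanishes on the subgroup $(g-1)M$ of finite
index, so $u_{E}=0$. Hence the map $V\dashrightarrow T$ is regular
at a general point of $E$. It sends $E$ to one of the finitely
many fixed points of $g$ on $T$. Choose local coordinates
$y_{1},\ldots,y_{n}$ at this point and a local equation $z$ of $E$
that are eigenvectors of $g$. The eigenvalue $\theta$ of $z$ is a
primitive $e$-th root of unity.

The eigenvalues of the $y_{i}$ are those of $g$ on
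$M\otimes\mathbb{C}$. So they have the form $\theta^{c_{i}}$ with
$0<c_{i}<e$, and they are permuted by complex conjugation. Thus
$\sum c_{i}=ne/2$. Since $g$ acts trivially on $\mathbb{C}(E)$, we
have $v_{E}(y_{i})\equiv c_{i}$ modulo $e$, and so
$v_{E}(y_{i})\geqslant c_{i}$. Up to a unit, the form $\omega$
equals
$$
y_{1}\cdots y_{n}\cdot\frac{dy_{1}}{y_{1}}\wedge\cdots\wedge\frac{dy_{n}}{y_{n}},
$$
which gives $a_{E}\geqslant\sum v_{E}(y_{i})\geqslant ne/2$.
\end{proof}

\section{Rational curves.}
\label{section:rational-curves}

We keep the notation $B$, $L$, $M$, $N$, $T$. Suppose that
$n\geqslant 4$ and that $B$ has positive genus. Let $\Gamma$ be a
finite group that acts faithfully on $B$, and acts on $M$ so that
the following conditions are satisfied:
\begin{itemize}
\item[(A)] no non-trivial element of $\Gamma$ fixes a non-zero
vector of $M$;%
\item[(B)] $\sum_{g\in\Gamma}|\langle gm,u\rangle|\geqslant
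4|\Gamma|$ for all non-zero $m\in M$ and $u\in N$.
\end{itemize}
Let $X$ be a projective variety with function field
$K=L(M)^{\Gamma}$.

Let $U\to S$ be a morphism of smooth projective varieties whose
general fiber is $\mathbb{P}^{1}$, and let $U\dashrightarrow X$ be
a dominant generically finite map. The algebra
$\mathbb{C}(U)\otimes_{K}L(M)$ is a product of fields. Let $V$ be
a smooth projective $\Gamma$-equivariant model of this algebra
such that the induced maps $V\to U$ and $q\colon V\to B$ are
morphisms. The variety $V$ may be disconnected, and we apply
Section~\ref{section:Laurent} to each of its components.

Let $C$ be a general fiber of $V\to S$. It is a smooth, possibly
disconnected, $\Gamma$-invariant curve. The action on $C$ is
generically free, $C/\Gamma\cong\mathbb{P}^{1}$, and
$E\cdot C\geqslant 0$ for every prime divisor $E\subset V$. This
section is devoted to the following statement.

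\begin{theorem}
\label{theorem:curves} For every irreducible element $f\in L[M]$,
there is an ordinary divisor $E\subset V$ such that $v_{E}(f)=1$
and $E\cdot C>0$.
\end{theorem}

We write $\sum^{\prime}$ for a sum over all prime divisors of $V$
that are not ordinary. Put
$$
A={\sum}^{\prime}a_{E}\,(E\cdot C),\qquad
\nu=\sum_{\substack{E\ \mathrm{horizontal}\\ u_{E}\ne 0}}E\cdot C.
$$
Here and below, only finitely many terms are non-zero.

\begin{lemma}
\label{lemma:Hurwitz} One has $A<2\nu$.
\end{lemma}

\begin{proof}
Let $e_{E}$ be the order of the subgroup of $\Gamma$ that fixes
$E$ pointwise. This subgroup is cyclic, and it is trivial if $E$
is horizontal. Being general, the curve $C$ meets the locus of
points with non-trivial stabilizer only at general points of the
divisors with $e_{E}>1$, and it does so transversally. So the
Hurwitz formula for $C\to\mathbb{P}^{1}$ reads
$$
K_{V}\cdot C=\deg(K_{C})=-2|\Gamma|+\sum_{E}(e_{E}-1)(E\cdot C).
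$$
Since $q^{*}(K_{B})\cdot C\geqslant 0$, the equivalence
\eqref{equation:canonical} gives
$$
-2|\Gamma|\geqslant{\sum}^{\prime}\big(a_{E}+b_{E}-e_{E}\big)(E\cdot C).
$$
There are four kinds of terms in this sum:
\begin{itemize}
\item if $E$ is vertical and $e_{E}=1$, then $b_{E}\geqslant e_{E}$;%
\item if $E$ is vertical and $e_{E}>1$, then $a_{E}\geqslant
2e_{E}$ by Lemma~\ref{lemma:age};%
\item if $E$ is horizontal and $u_{E}=0$, then $a_{E}\geqslant
2=2e_{E}$ by Remark~\ref{remark:ordinary};%
\item if $E$ is horizontal and $u_{E}\ne 0$, then
$a_{E}+b_{E}-e_{E}\geqslant a_{E}/2-1$.
\end{itemize}
In the first three cases $a_{E}+b_{E}-e_{E}\geqslant a_{E}/2$.
Hence $-2|\Gamma|\geqslant A/2-\nu$.
\end{proof}

Suppose that Theorem~\ref{theorem:curves} fails for some
$f=\sum\alpha_{m}x^{m}$. By Remark~\ref{remark:ordinary}, every
ordinary divisor $E$ then satisfies $v_{E}(f)(E\cdot C)=0$. Since
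a principal divisor has degree zero on $C$, we obtain
\begin{equation}
\label{equation:degree} {\sum}^{\prime}v_{E}(f)(E\cdot C)=0.
\end{equation}

Put $\ell=\ell(f)$. Choose points $y_{+}$ and $y_{-}$ of the
Newton polytope of $f$ and a non-zero vector $m_{0}\in M$ such
that $y_{+}-y_{-}=\ell m_{0}$.

\begin{lemma}
\label{lemma:height} One has
$$
\sum_{E\ \mathrm{horizontal}}\big|\langle m_{0},u_{E}\rangle\big|\,(E\cdot C)\leqslant 2A.
$$
\end{lemma}

\begin{proof}
Write $y_{\pm}=\sum c^{\pm}_{m}m$ as convex combinations of the
exponents that occur in $f$, and consider the $\mathbb{R}$-divisors
$$
D^{\pm}=\sum_{m}c^{\pm}_{m}\,\mathrm{div}\big(\alpha_{m}x^{m}\big)=\sum_{E}d^{\pm}_{E}E
$$
on $V$. They have no ordinary components, and $D^{\pm}\cdot C=0$.
For every $E$, we have
$$
w_{E}(f)\leqslant\min\big(d^{+}_{E},d^{-}_{E}\big)=\frac{d^{+}_{E}+d^{-}_{E}}{2}-\frac{|d^{+}_{E}-d^{-}_{E}|}{2}.
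$$
So \eqref{equation:degree} and Theorem~\ref{theorem:local} imply
that
$$
0\leqslant{\sum}^{\prime}\big(w_{E}(f)+\ell a_{E}\big)(E\cdot C)\leqslant
\ell A-\frac{1}{2}{\sum}^{\prime}\big|d^{+}_{E}-d^{-}_{E}\big|\,(E\cdot C).
$$
If $E$ is horizontal, then
$d^{+}_{E}-d^{-}_{E}=\ell\langle m_{0},u_{E}\rangle$. The lemma
follows by discarding the vertical terms of the last sum.
\end{proof}

The group $\Gamma$ permutes the horizontal divisors and preserves
their intersection numbers with $C$. So the sum in
Lemma~\ref{lemma:height} does not change when $m_{0}$ is replaced
by $gm_{0}$ with $g\in\Gamma$. Averaging over $g$ and using
condition (B), we get $4\nu\leqslant 2A$. This contradicts
Lemma~\ref{lemma:Hurwitz}, and Theorem~\ref{theorem:curves} is
proved.

\section{Quaternion lattices.}
\label{section:lattices}

Let $p$ be an odd prime, and let $\zeta$ be a primitive $p$-th
root of unity. The field $F=\mathbb{Q}(\zeta+\zeta^{-1})$ has
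degree $d=(p-1)/2$ and discriminant $p^{d-1}$. Let $R$ be its ring
of integers, let $h_{F}$ be its class number, and let
$\mathfrak{p}=(\zeta-\zeta^{-1})^{2}R$ be the prime over $p$. Put
$$
H=\mathbb{Q}(\zeta)\oplus\mathbb{Q}(\zeta)j,\qquad
\Lambda=\mathbb{Z}[\zeta]\oplus\mathbb{Z}[\zeta]j,
$$
where $j^{2}=-1$ and $j\zeta=\zeta^{-1}j$. Then $H$ is a totally
definite quaternion algebra over $F$, and $\Lambda$ is an
$R$-order in it. From now on, $\Gamma\subset\Lambda^{\times}$ is
the group of order $4p$ generated by $\zeta$ and $j$. It spans
$\Lambda$ over $\mathbb{Z}$.

A non-zero left ideal $M\subset\Lambda$ is a $\Gamma$-lattice of
rank $2p-2$. It satisfies (A), because $H$ is a division algebra.
It is \emph{stably free} if
$M\oplus\Lambda^{r}\cong\Lambda^{r+1}$ for some $r$. The lattice
that we need is provided by the next result.

\begin{theorem}
\label{theorem:lattice} If $p$ is sufficiently large, then some
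stably free left ideal of $\Lambda$ satisfies condition
$\mathrm{(B)}$.
\end{theorem}

Let $\mathcal{O}\supset\Lambda$ be a maximal order. It lies in the
dual of $\Lambda$ with respect to the reduced trace, which is
$(\zeta-\zeta^{-1})^{-1}\Lambda$. Hence
$\mathfrak{p}\mathcal{O}\subset\Lambda$. In particular, $\Lambda$
is maximal away from $\mathfrak{p}$.

Let $\mathrm{Cls}(\Lambda)$ be the finite set of isomorphism
classes of locally principal left ideals of $\Lambda$. We denote
finite adelic completions by hats.

\begin{lemma}
\label{lemma:many} The set $\mathrm{Cls}(\Lambda)$ contains at
least $p^{3(d-1)/2}(8\pi^{2})^{-d}$ stably free classes.
\end{lemma}

\begin{proof}
The mass of a class is $1/[O^{\times}:R^{\times}]$, where $O$ is
the right order of an ideal in it. So it is at most $1$. We use
three facts, all of which can be found in \cite{SmVo19}:
\begin{itemize}
\item the stably free classes form the fiber over the identity of
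the reduced norm map
$$
\mathrm{Cls}(\Lambda)\longrightarrow
G=F^{\times}_{>0}\backslash\widehat{F}^{\times}/\mathrm{nrd}\big(\widehat{\Lambda}^{\times}\big),
$$
which is a theorem of Fr\"ohlich;%
\item the fibers of this map over all elements of $G$ have the
same total mass;%
\item the total mass of $\mathrm{Cls}(\Lambda)$ equals
$2\zeta_{F}(2)(2\pi)^{-2d}p^{3(d-1)/2}h_{F}$ times a product of
local factors, each of which is at least $1$ (the Eichler mass
formula).
\end{itemize}
Since $\Lambda$ is maximal away from $\mathfrak{p}$, the group
$\mathrm{nrd}(\widehat{\Lambda}^{\times})$ contains all local
units away from $\mathfrak{p}$. It also contains the squares of
the units at the odd prime $\mathfrak{p}$. So its index in
$\widehat{R}^{\times}$ is at most $2$, and
$|G|\leqslant 2^{d+1}h_{F}$. As $\zeta_{F}(2)>1$, the lemma
follows.
\end{proof}

In the rest of this section, $c_{0}$, $c_{1}$ and $c_{2}$ are
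constants independent of $p$.

\begin{lemma}
\label{lemma:between} Let $\gamma\in\mathcal{O}$ be non-zero, and
put $Q=\mathrm{N}_{F/\mathbb{Q}}(\mathrm{nrd}(\gamma))$. Then at
most $c_{1}^{d}Q^{7/10}$ left ideals of $\mathcal{O}$ contain
$\gamma$.
\end{lemma}

\begin{proof}
We count locally at a prime $\mathfrak{q}\subset R$. Let $\kappa$
be its norm, and let $e$ be the order of $\mathrm{nrd}(\gamma)$ at
$\mathfrak{q}$. If $H$ is ramified at $\mathfrak{q}$, there are
$e+1$ local ideals containing $\gamma$. Otherwise
$\mathcal{O}_{\mathfrak{q}}$ is the ring of $2\times 2$ matrices
over $R_{\mathfrak{q}}$, and these ideals correspond to the
submodules of
$$
R/\mathfrak{q}^{e_{1}}\oplus R/\mathfrak{q}^{e_{2}},
$$
where $e_{1}\geqslant e_{2}$ and $e_{1}+e_{2}=e$. A submodule is
determined by its intersection with the first summand, its
projection to the second, and a homomorphism from this projection
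to the quotient of the first summand by that intersection. So
there are at most $(e_{1}+1)(e_{2}+1)\kappa^{e_{2}}$ submodules.

In both cases, the local count is at most
$(e+1)^{2}\kappa^{e/2}$. If $\kappa\geqslant 2^{10}$, then
$(e+1)^{2}\leqslant\kappa^{e/5}$. There are at most $2^{10}d$
other primes, and for them
$(e+1)^{2}\leqslant c_{0}\kappa^{e/5}$. It remains to multiply the
local counts.
\end{proof}

\begin{lemma}
\label{lemma:few} At most $c_{2}^{d}\,p^{7d/5}$ classes in
$\mathrm{Cls}(\Lambda)$ violate condition $\mathrm{(B)}$.
\end{lemma}

\begin{proof}
Let $M$ be an ideal in such a class. Choose non-zero $m\in M$ and
$u\in N$ such that $\sum_{g}|\langle gm,u\rangle|<16p$. The map
$$
M\longrightarrow\mathbb{Z}[\Gamma],\qquad
y\longmapsto\sum_{g\in\Gamma}\big\langle g^{-1}y,u\big\rangle g
$$
is $\Gamma$-equivariant and non-zero. The module
$M\otimes\mathbb{Q}\cong H$ is simple. So this map is injective,
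and its image lies in the simple factor of $\mathbb{Q}[\Gamma]$
that projects isomorphically onto $H$. Composing it with
$\mathbb{Z}[\Gamma]\to\Lambda$, we get an embedding
$\iota\colon M\to\Lambda$ of left $\Lambda$-modules.

Put $\gamma=\iota(m)$. It is an integral combination of the $4p$
elements of $\Gamma$, and the absolute values of the coefficients
sum to less than $16p$. So there are at most
$$
2^{4p}\binom{20p}{4p}\leqslant 2^{24p}
$$
possibilities for $\gamma$. At every real place of $F$, the
elements of $\Gamma$ are unit quaternions. Hence
$\mathrm{N}_{F/\mathbb{Q}}(\mathrm{nrd}(\gamma))\leqslant(16p)^{2d}$.

The left ideal $\mathcal{O}\iota(M)\subset\mathcal{O}$ contains
$\gamma$. By Lemma~\ref{lemma:between}, there are at most
$2^{24p}c_{1}^{d}(16p)^{7d/5}$ possibilities for it. Its class is
the image of the class of $M$ under the map
$$
\mathrm{Cls}(\Lambda)=\widehat{\Lambda}^{\times}\backslash\widehat{H}^{\times}/H^{\times}\longrightarrow
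\widehat{\mathcal{O}}^{\times}\backslash\widehat{H}^{\times}/H^{\times}=\mathrm{Cls}(\mathcal{O}).
$$
Every fiber of this map has at most
$[\widehat{\mathcal{O}}^{\times}:\widehat{\Lambda}^{\times}]\leqslant|\mathcal{O}/\mathfrak{p}\mathcal{O}|=p^{4}$
elements. Since $p=2d+1$, we obtain the required bound.
\end{proof}

As $7/5<3/2$, Theorem~\ref{theorem:lattice} follows from
Lemmas~\ref{lemma:many} and \ref{lemma:few}.

\begin{lemma}
\label{lemma:stably-rational} Let $M$ be a stably free left ideal
of $\Lambda$, and let $L/k$ be a Galois extension with group
$\Gamma$. Then the field $L(M)^{\Gamma}$ is stably rational over
$k$.
\end{lemma}

\begin{proof}
This is the function field of the $k$-torus $\mathcal{T}_{M}$ with
character lattice $M$. We have
$\mathcal{T}_{M}\times\mathcal{T}_{\Lambda}^{r}\cong\mathcal{T}_{\Lambda}^{r+1}$,
so it is enough to show that $\mathcal{T}_{\Lambda}$ is stably
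rational. A torus is stably rational if its character lattice is
the kernel of a surjection of permutation lattices (see
\cite{Vo98}). The lattice $\Lambda$ is induced from the lattice
$\mathbb{Z}[\zeta]$ of the subgroup
$\mu_{p}\times\mu_{2}\subset\Gamma$, so it suffices to write
$\mathbb{Z}[\zeta]$ as such a kernel.

The two projections give a map
$\mathbb{Z}[\mu_{p}\times\mu_{2}]\to\mathbb{Z}[\mu_{p}]\oplus\mathbb{Z}[\mu_{2}]$
of group rings. Its kernel is the tensor product of the two
augmentation ideals, which is isomorphic to $\mathbb{Z}[\zeta]$.
Its image consists of the pairs with equal augmentations. Extend
it to $\mathbb{Z}[\mu_{p}\times\mu_{2}]\oplus\mathbb{Z}$ by
sending $1\in\mathbb{Z}$ to the invariant pair with augmentations
$p$ and $p-1$. The extended map is surjective and has the same
kernel.
\end{proof}

\section{Galois covers.}
\label{section:Galois-covers}

We now deduce Theorem~\ref{theorem:main}. Fix $p$ and $M$ as in
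Theorem~\ref{theorem:lattice}. We say that a Galois extension
$L/k$ with group $\Gamma$ is \emph{admissible} if
$k\cong\mathbb{C}(t)$ and every intermediate field other than $k$
has positive genus. In this case
Section~\ref{section:rational-curves} applies to the field
$K=L(M)^{\Gamma}$.

\begin{lemma}
\label{lemma:admissible} Admissible extensions exist.
\end{lemma}

\begin{proof}
Consider the sequence formed by $|\Gamma|$ copies of the pair
$g,g^{-1}$ for every non-trivial $g\in\Gamma$. By the Riemann
existence theorem, it is the sequence of local monodromies of a
connected $\Gamma$-cover $B\to\mathbb{P}^{1}$. Let
$\Gamma^{\prime}$ be a proper subgroup of $\Gamma$. An element
outside $\Gamma^{\prime}$ acts non-trivially on
$\Gamma/\Gamma^{\prime}$, so the cover
$B/\Gamma^{\prime}\to\mathbb{P}^{1}$ has at least $2|\Gamma|$
branch points. Its degree is at most $|\Gamma|$. Hence
$B/\Gamma^{\prime}$ has positive genus by the Hurwitz formula.
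\end{proof}

Let $L/k$ be any admissible extension, put $K=L(M)^{\Gamma}$, and
let $X$ be a smooth projective variety with function field $K$.
Then $X$ has dimension $2p-1$, and it is stably rational by
Lemma~\ref{lemma:stably-rational}.

\begin{lemma}
\label{lemma:no-fibration} The variety $X$ is not birational to a
fibration into rational curves.
\end{lemma}

\begin{proof}
Suppose that it is. Then we can apply
Section~\ref{section:rational-curves} with $\mathbb{C}(U)=K$.
Since $\dim(S)\geqslant 2$, there is a function
$\varphi\in\mathbb{C}(S)$ that does not belong to $L$. Replacing
$\varphi$ by $1/\varphi$ or by $\varphi+1$ if necessary, we may
assume that $\varphi$ vanishes along the divisor of an irreducible
element $f\in L[M]$.

Let $E$ be the divisor given by Theorem~\ref{theorem:curves}. Then
$v_{E}(\varphi)>0$ by Remark~\ref{remark:ordinary}. On the other
hand, $E$ dominates $S$, because $E\cdot C>0$. So $v_{E}$ is
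trivial on $\mathbb{C}(S)$, a contradiction.
\end{proof}

Let $Y\dashrightarrow X$ be a Galois cover such that $Y$ is
rationally connected, and put $K^{\prime}=\mathbb{C}(Y)$. We work
in a fixed algebraic closure of $L(M)$ that contains $K^{\prime}$,
and denote by $\bar{k}$ the algebraic closure of $k$ in it. Note
that $KL=L(M)$ and $K\bar{k}=\bar{k}(M)$.

\begin{lemma}
\label{lemma:unramified} One has
$K^{\prime}\bar{k}=\bar{k}(M^{\prime})$ for a lattice
$M^{\prime}\subset M\otimes\mathbb{Q}$ containing $M$.
\end{lemma}

\begin{proof}
The variety $Y$ is uniruled. So we can choose $U\to S$ as in
Section~\ref{section:rational-curves} such that
$K^{\prime}\subset\mathbb{C}(U)$. Let $f\in L[M]$ be irreducible,
and let $E\subset V$ be the divisor given by
Theorem~\ref{theorem:curves}. Since $K^{\prime}/K$ is Galois, the
function field of the component of $V$ containing $E$ contains a
copy of the extension $K^{\prime}L$ of $L(M)$. The restriction of
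$v_{E}$ to this copy extends the $f$-adic valuation with
ramification index one. The extension $K^{\prime}L/L(M)$ is
Galois, so every extension of the $f$-adic valuation to
$K^{\prime}L$ is unramified.

This holds for every $f$. By purity of the branch locus, the
normalization of $\mathrm{Spec}\,L[M]$ in $K^{\prime}L$ is
\'etale. Every connected finite \'etale cover of a torus over
$\bar{k}$ is given by an isogeny, and the lemma follows.
\end{proof}

Let $k^{\prime}$ be the algebraic closure of $k$ in $K^{\prime}$,
and put $L^{\prime}=Lk^{\prime}$.

\begin{lemma}
\label{lemma:base-change} The extension $L^{\prime}/k^{\prime}$ is
admissible, and $K^{\prime}=L^{\prime}(M)^{\Gamma}$.
\end{lemma}

\begin{proof}
The curve with function field $k^{\prime}$ is dominated by $Y$, so
it is rational. Hence $L\cap k^{\prime}$ has genus zero, and
$L\cap k^{\prime}=k$ by admissibility. So $L^{\prime}/k^{\prime}$
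is Galois with group $\Gamma$. Its intermediate fields are the
fields $L_{1}k^{\prime}$ with $k\subset L_{1}\subset L$, and they
have positive genus when $L_{1}\ne k$. Thus
$L^{\prime}/k^{\prime}$ is admissible.

Put $K_{1}=Kk^{\prime}=L^{\prime}(M)^{\Gamma}$. The fields
$K^{\prime}$ and $K_{1}\bar{k}=\bar{k}(M)$ are Galois over
$K_{1}$. They are linearly disjoint over $K_{1}$, because
$k^{\prime}$ is algebraically closed in $K^{\prime}$. Therefore
$$
\mathrm{Gal}\big(\bar{k}(M^{\prime})/K_{1}\big)=\mathrm{Gal}\big(K^{\prime}/K_{1}\big)\times\mathrm{Gal}\big(\bar{k}/k^{\prime}\big),
$$
and the second factor acts trivially on the first by conjugation.

By Kummer theory, the first factor is
$\mathrm{Hom}(M^{\prime}/M,\mathbb{C}^{\times})$, the lattice
$M^{\prime}$ is $\Gamma$-invariant, and the conjugation action is
induced by the surjection
$\mathrm{Gal}(\bar{k}/k^{\prime})\to\Gamma$ and the action of
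$\Gamma$ on $M^{\prime}/M$. So $\Gamma$ acts trivially on
$M^{\prime}/M$. Since $-1\in\Gamma$, this group is killed by $2$.
Since $1+\zeta+\cdots+\zeta^{p-1}=0$, it is killed by $p$. Hence
$M^{\prime}=M$, and $K^{\prime}=K_{1}$.
\end{proof}

Finally, let
$Y=X_{r}\dashrightarrow\cdots\dashrightarrow X_{0}=X$ be a
sequence of Galois covers such that $Y$ is rationally connected.
Then every $X_{i}$ is rationally connected. Applying
Lemma~\ref{lemma:base-change} $r$ times, we find an admissible
extension $L_{r}/k_{r}$ such that
$\mathbb{C}(Y)=L_{r}(M)^{\Gamma}$. By
Lemma~\ref{lemma:no-fibration}, the variety $Y$ is not birational
to a fibration into rational curves. Theorem~\ref{theorem:main} is
proved.

\end{document}
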